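\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\x}{{\rm x}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\boF}{\mathcal{F}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boO}{\mathcal{O}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\boX}{\mathcal{X}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Korteweg-de Vries limit of nonlinear Schr\"odinger equations with finite free energy}
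\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Korteweg-de Vries approximation of the one-dimensional Gross-Pitaevskii equation is known for regular long waves. We prove that it holds as soon as the temperature and the excess free energy are at most of order $\eps^3$, where $1/\eps$ is the wavelength. The result is valid on the whole line, in and out of equilibrium, and for general polynomial nonlinearities. At zero temperature, it gives the limit under a bound on the energy alone. At temperatures of order $\eps^3$, the data of the limit equation contain a white noise. The proof constructs an approximate Lax pair at the microscopic scale, and does not require the Schr\"odinger equation to be integrable.
\end{abstract}

\section{Introduction}

This paper deals with long waves for the nonlinear Schr\"odinger equation
\begin{equation}
\tag{NLS}\label{NLS}
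i \partial_t \Psi + \partial_\x^2 \Psi = f(|\Psi|^2) \Psi \quad \text{on } \R \times \R,
\end{equation}
near the constant states of modulus one. The nonlinearity is a real polynomial such that
$$f(1) = 0, \quad f'(1) = 1, \quad F(\rho) \equiv \int_1^\rho f > 0 \ \text{ for } 0 \leq \rho \neq 1, \quad \Gamma \equiv 1 + \frac{f''(1)}{3} \neq 0.$$
In particular, $F(\rho) \geq c (\rho - 1)^2$ for $\rho \geq 0$. The Gross-Pitaevskii equation corresponds to $f(\rho) = \rho - 1$. The Hamiltonian is
$$E(\Psi) = \frac12 \int_\R \Big( |\partial_\x \Psi|^2 + F(|\Psi|^2) \Big).$$

Write $\Psi = \sqrt{\rho} \exp i \varphi$ where $\Psi$ does not vanish. A small long perturbation of a constant splits into two sound waves of speeds $\mp \sqrt2$. We follow them through the functions
\begin{equation}
\label{slow}
q_\eps^\pm(x, \tau) = \frac{\Gamma}{2 \eps^2} \Big( \rho - 1 \mp \sqrt2\, \partial_\x \varphi \Big)(\x, t), \qquad x = \eps (\pm \x + \sqrt2\, t), \quad \tau = \frac{\eps^3 t}{2 \sqrt2}.
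\end{equation}
A formal expansion \cite{ZK} predicts that, as $\eps \to 0$, both solve the Korteweg-de Vries equation
\begin{equation}
\tag{KdV}\label{KdV}
\partial_\tau q + \partial_x^3 q - 6 q \partial_x q = 0.
\end{equation}

For the Gross-Pitaevskii equation, B\'ethuel, Gravejat, Saut and Smets \cite{BGSS1} justified this prediction for a single wave bounded in $H^3(\R)$, by means of higher order conservation laws (their $U_\eps$ is our $-6 q_\eps^+$). They later treated two waves of higher regularity \cite{BGSS2}. Chiron and Rousset \cite{CR} allowed general nonlinearities, and reached profiles bounded in $H^1(\R)$ when the second wave is of size $\eps$. Further error estimates are given in \cite{Chiron,ST}, and an extension to the hierarchies in \cite{Wegner}. To our knowledge, all the results for \eqref{NLS} require at least one derivative of the profiles. For the related Fermi-Pasta-Ulam chain, Sobolev spaces of lower order have been reached by dispersive estimates \cite{HJ,KL}.

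The energy does not provide such regularity. The natural bound $E(\Psi) \leq K \eps^3$ controls $q_\eps^\pm$ in $L^2(\R)$ only, and it allows a fixed fraction of the energy to sit at microscopic wavelengths, where the expansion is meaningless. At positive temperature, the situation is worse. Thermal fluctuations occupy every wavelength, have infinite energy on every interval, and do not decay at infinity. Our purpose is to show that the \eqref{KdV} limit holds nevertheless.

We first describe the solutions that we consider. The Gibbs measure $\mu_T$ at temperature $T > 0$ is formally proportional to $\exp(-E/T)$. It is defined through the Feynman-Kac formula (see Section \ref{Notime}). An \emph{equilibrium solution} is a random continuous function $\Psi$ which solves \eqref{NLS} in the sense of distributions, and such that $\Psi(\cdot, t)$ has law $\mu_T$ for every $t$. Such solutions are given by a standard compactness argument (see \cite{Bo00,CdS} and Remark \ref{existence}). Uniqueness is a more delicate matter \cite{Bo00,BS}, and we will not need it.

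Let $\PP_{\rm eq}$ be the law of any equilibrium solution, and let $\nu \ll \mu_T$ be a probability measure. We call \emph{solution at temperature $T$}, with initial law $\nu$, a random function of law $\frac{d\nu}{d\mu_T}(\Psi(\cdot, 0))\, \PP_{\rm eq}$. In other words, the dynamics is unchanged, and the initial datum is drawn from $\nu$. Its free energy, relative to equilibrium, is
$$\boF(\Psi) = T \int \log \Big( \frac{d\nu}{d\mu_T} \Big) d\nu.$$
A solution at temperature $T = 0$ is a deterministic solution with finite conserved energy, and we then set $\boF(\Psi) = E(\Psi)$.

The limit will take place in the space
$$\boX = \big\{ q = \partial_x w, \ w \in C(\R, \R), \ w(0) = 0 \big\},$$
endowed with the locally uniform convergence of $w$. This space contains $L^2(\R)$ and almost every white noise. Since $q^2$ is not defined on $\boX$, we interpret \eqref{KdV} through its Lax pair. We call \emph{admissible} the solutions in this sense which satisfy two mild bounds (see Definition \ref{admissible}). The Cauchy problem has at most one such solution.

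\begin{theorem}
\label{unique}
Two admissible solutions to \eqref{KdV} with the same initial datum are equal.
\end{theorem}

We denote by $\boK(q_0) \in C(\R, \boX)$ the admissible solution with datum $q_0$, when there is one. This notion agrees with the known ones.

\begin{prop}
\label{known}
The solutions with data in $L^2(\R)$ constructed by Bourgain \cite{Bo93} are admissible. So are, almost surely, the solutions with white noise data on the line constructed by Killip, Murphy and Vi\c{s}an \cite{KMV}.
\end{prop}

In the setting of the next theorem, we will see that $\Psi$ does not vanish for $|x|, |\tau| \leq 1/\eps$, with probability tending to one. Formula \eqref{slow} makes sense there. Elsewhere, we extend $q_\eps^\pm$ in any measurable way as elements of $C(\R, \boX)$; this choice has no effect on the limit. Our main result is the following.

\begin{theorem}
\label{main}
Let $\eps \to 0$ along a sequence, and let $\Psi_\eps$ be solutions to \eqref{NLS} at temperatures $T_\eps \geq 0$ such that
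\begin{equation}
\label{hyp}
T_\eps + \boF(\Psi_\eps) \leq K_0 \eps^3.
\end{equation}
Then the laws of $(q_\eps^+, q_\eps^-)$ are tight in $C(\R, \boX)^2$, and every limit point is carried by pairs of admissible solutions to \eqref{KdV}. If the initial data converge in law in $\boX^2$ to $(q_0^+, q_0^-)$, then $\boK(q_0^\pm)$ exist almost surely, and
$$(q_\eps^+, q_\eps^-) \to \big( \boK(q_0^+), \boK(q_0^-) \big) \quad \text{in law in } C(\R, \boX)^2.$$
\end{theorem}

At zero temperature, this removes the assumptions of regularity and of preparation from the convergence results of \cite{BGSS1,BGSS2,CR}.

\begin{cor}
\label{energy}
Assume that $T_\eps = 0$, that $E(\Psi_\eps) \leq K_0 \eps^3$, and that $q_\eps^\pm(\cdot, 0) \rightharpoonup q_0^\pm$ in $L^2(\R)$. Let $q^\pm \in C(\R, L^2(\R))$ be the solutions to \eqref{KdV} with data $q_0^\pm$. Then $q_\eps^\pm(\cdot, \tau) \rightharpoonup q^\pm(\cdot, \tau)$ in $L^2(\R)$, locally uniformly in $\tau$. If the data converge strongly, and if $\| \partial_\x |\Psi_\eps|(\cdot, 0) \|_{L^2}^2 = o(\eps^3)$, then $q_\eps^\pm \to q^\pm$ in $C(\R, L^2(\R))$.
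\end{cor}

At positive temperature, we may superpose arbitrary waves on the thermal background.

\begin{cor}
\label{thermal}
Assume that $T_\eps > 0$ and $T_\eps/\eps^3 \to T_0 \in [0, + \infty)$. Given $a^\pm \in L^2(\R)$, let the initial law be the Girsanov shift \eqref{shift} of $\mu_{T_\eps}$, whose free energy is $\frac{\eps^3}{2\Gamma^2} (\|a^+\|_{L^2}^2 + \|a^-\|_{L^2}^2)$. Then, jointly in law,
$$q_\eps^\pm \to \boK \big( a^\pm + \Gamma \sqrt{T_0}\, \xi^\pm \big),$$
where $\xi^+$ and $\xi^-$ are independent standard white noises. In particular, for $a^\pm = 0$ and $T_0 > 0$, the equilibrium fluctuations of \eqref{NLS} converge to two independent copies of the white noise flow of \cite{KMV}.
\end{cor}

\begin{remark}
Corollary \ref{thermal} identifies $\eps^3$ as the critical temperature. Below it, the deterministic \eqref{KdV} dynamics, for instance a collision of solitons, is not affected by the background. At this temperature, the noise has the same size as the waves, and interacts nonlinearly with them. Unlike the results of \cite{BGSS1,BGSS2}, ours come without a rate, and they concern bounded intervals of the slow time $\tau$.
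\end{remark}

Let us now outline the proofs. We set $\sigma = \eps^{3/2}$, and write $\|\cdot\|_p$ for the norm of $L^p(\PP)$, $2 \leq p < \infty$. Assumption \eqref{hyp} is only used through two estimates, which are uniform in $\x$, $t$ and $\eps$. The first one is local,
\begin{equation}
\tag{H1}\label{H1}
\big\| |\Psi(\x, t)| - 1 \big\|_p \leq C_p \sigma, \qquad \| \Psi(\x + h, t) - \Psi(\x, t) \|_p \leq C_p \sigma \sqrt{h} \quad (0 < h \leq 1).
\end{equation}
The second one concerns the density of mass $g = \rho - 1$ and the discrete density of momentum $g = \Pi \equiv \Im \big( \overline{\Psi}\, \Psi(\cdot + 1, \cdot) \big)$. For each of them, and for each $t$, there is a continuous process $W$ such that, for all $h > 0$,
\begin{equation}
\tag{H2}\label{H2}
\begin{gathered}
\| W(\x + h) - W(\x) \|_p \leq C \sqrt{p h},\\
\Big\| \int_\x^{\x + h} g(\cdot, t) - \sigma \big( W(\x + h) - W(\x) \big) \Big\|_p \leq C_p (\sigma + \sigma^2 h).
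\end{gathered}
\end{equation}

\begin{prop}
\label{apriori}
Assume \eqref{hyp}, and let $A \geq 4 K_0$. For small $\eps$, estimates \eqref{H1} and \eqref{H2} hold conditionally on an event of probability at least $1 - 2K_0/A$, with constants depending only on $f$, $K_0$ and $A$.
\end{prop}

Under these bounds, the error made by inserting $q_\eps^+$ into \eqref{KdV} is not small, and may not even be defined. We use instead a weaker notion of consistency. With primes denoting space derivatives, set
$$\boR(Q, B) = \partial_\tau Q + \frac12 B''' - 2 Q B' - Q' B.$$
The equation $\boR(Q, B) = 0$ is the compatibility condition for $\psi'' = Q \psi$ and $\partial_\tau \psi = B \psi' - \frac12 B' \psi$, and \eqref{KdV} is the case $B = 2Q$. Let $Q$ be smooth in $x$ and $C^1$ in $\tau$. We say that $Q$ is a \emph{$\delta$-solution} on a rectangle if there exist $B$ and $S$, smooth in $x$, and $g_1, \ldots, g_5$ such that
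\begin{equation}
\label{delta}
\boR(Q, B) = g_1' + g_2, \quad B = 2 Q + S' + g_3, \quad S Q = g_4' + g_5, \quad |S|, |g_i| \leq \delta.
\end{equation}
Limits in $C(\R, \boX)$ of $o(1)$-solutions satisfy the Lax formulation of \eqref{KdV}. The central step of the paper is therefore

\begin{prop}
\label{normal}
Assume \eqref{H1} and \eqref{H2}. There exist real random functions $Q_\eps$ such that, on any compact rectangle and with probability tending to one, $Q_\eps$ is an $\eps^{1/5}$-solution and $|\int_0^x (Q_\eps - q_\eps^+)| \leq \eps^{1/5}$.
\end{prop}

The function $Q_\eps$ is given by a normal form, in the spirit of Shatah \cite{Shatah} and Kodama \cite{Kodama}. We expand in the amplitude $\sigma$ only, and keep all the frequencies. Some resonant interactions cannot be removed in this way. The point is that we are free to correct $B$, so that every third derivative can be absorbed in $B'''$. The quadratic homological equation thus has to be solved only modulo the cube of the output frequency. By reversibility, just two obstructions remain. One fixes the constant $\Gamma$. The other is the advection by the opposite wave, and we remove it by a change of the space variable. The cubic equation has no obstruction, again by reversibility. In the slow variables, the remaining errors have sizes $\sigma^3/\eps^4 = \eps^{1/2}$ and $\sigma^4/\eps^5 = \eps$.

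\begin{remark}
The idea of defining rough solutions through the Schr\"odinger operator comes from the Green solutions of \cite{KMV}, where the question of uniqueness is raised. Uniqueness has been proved for bounded solutions in \cite{CKV}, and for Green solutions in $H^{-1}(\R)$ in \cite{Ouyang}. Our proof of Theorem \ref{unique} combines the classical transport of Weyl solutions (see e.g. \cite{EGT}) with a Phragm\'en-Lindel\"of argument modelled on Bennewitz's proof \cite{Be} of the Borg-Marchenko theorem. The general scheme, compactness followed by uniqueness for an intrinsic notion of solution, is also that of \cite{GJ,GP} for the KPZ equation.
\end{remark}

Section \ref{Cauchy} is about the limit equation, and contains the proofs of Theorem \ref{unique} and Proposition \ref{known}. Proposition \ref{normal} is proved in Section \ref{Normalform}, and Proposition \ref{apriori} in Section \ref{Notime}. We deduce Theorem \ref{main} and its corollaries in Section \ref{Compactness}.

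\section{The Cauchy problem for the Korteweg-de Vries equation}
\label{Cauchy}

\subsection{Lax solutions}

Let $q = w' \in \boX$ and $z \in \C$. The equation
\begin{equation}
\label{schr}
\psi'' = (q - z) \psi
\end{equation}
is a linear system with continuous coefficients for $(\psi, \psi' - w \psi)$. Its solutions are $C^1$. They depend continuously on $w$, and are entire in $z$. On a compact interval where $w$ oscillates by at most $M$, they grow at most by a factor $\exp C (1 + M + |z|^{1/2})$. Given two solutions with $\psi_1 \psi_2' - \psi_1' \psi_2 = 1$, the kernel
$$D(x_1, x_2) = \psi_1(x_1) \psi_2(x_2) - \psi_2(x_1) \psi_1(x_2)$$
depends only on $q$ and $z$. When $q$ is smooth, the second operator of the Lax pair is $P \psi = (2q + 4z) \psi' - q' \psi$. On solutions to \eqref{schr}, it is equal to
\begin{equation}
\label{P}
P \psi = - \psi''' + 3 \Big( w \psi' - \frac{w^2}{2} \psi + z \psi \Big)' + \frac32 w^2 \psi' + 3 z w \psi.
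\end{equation}
We use \eqref{P} as a definition for any $q \in \boX$. By density, it is unchanged when a constant is added to $w$. We write $P_i$ for its action in the variable $x_i$.

\begin{definition}
\label{admissible}
A function $q = w' \in C(\R, \boX)$ is a \emph{Lax solution} to \eqref{KdV} if
\begin{equation}
\label{lax}
\partial_\tau D = P_1 D + P_2 D \quad \text{in } \mathcal{D}'(\R^3),
\end{equation}
for every $z \in \C$. It is \emph{admissible} if moreover, for every compact interval $I$,
\begin{equation}
\label{A1}
\liminf_{n \to \pm \infty} \ \sup_{\tau \in I} \ \osc_{[n, n+1]} w(\cdot, \tau) < + \infty
\end{equation}
for both signs, and, as $\delta \to 0$,
\begin{equation}
\label{A2}
\int_I \int_0^1 \int_{|h| \leq \delta} |w(x + h, \tau) - w(x, \tau)|^2 \, dh\, dx\, d\tau = o \big( \delta^2 |\log \delta| \big).
\end{equation}
\end{definition}

Both sides of \eqref{lax} depend continuously on $q$, so that Lax solutions form a closed subset of $C(\R, \boX)$.

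We will use two identities for $\boR$. The first one is
\begin{equation}
\label{galileo}
\boR(Q - z, B + 4z) = \boR(Q, B) + 2 z (B - 2Q)'.
\end{equation}
The second one is its classical covariance under a time-dependent diffeomorphism $Z$ (see e.g. \cite{Segal}),
\begin{equation}
\label{covariance}
\begin{gathered}
\boR \Big( Z^* Q, \frac{B \circ Z + \partial_\tau Z}{Z'} \Big) = (Z')^2\, \boR(Q, B) \circ Z,\\
\text{where} \quad Z^* Q = (Z')^2\, Q \circ Z - \frac{Z'''}{2 Z'} + \frac34 \Big( \frac{Z''}{Z'} \Big)^2.
\end{gathered}
\end{equation}
It expresses that $Q \mapsto Z^* Q$ is the action induced by $\psi \mapsto (Z')^{-1/2} \psi \circ Z$, whose generator along a vector field $B$ is $- \frac12 B''' + 2 Q B' + Q' B$.

In the sequel, $I$ and $J$ are compact intervals, and $[w]_J$ is the H\"older seminorm of exponent $1/3$ on $J$.

\begin{lemma}
\label{consistency}
Let $Q = w'$ be a real or complex $\delta$-solution on $J \times I$. For $z \in \C$ and $\tau \in I$,
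$$\| \partial_\tau D - P_1 D - P_2 D \|_{W^{-2, \infty}(J^2)} \leq C \delta \exp \big( C \osc_J w(\cdot, \tau) \big),$$
where $C$ depends only on $z$ and $|J|$.
\end{lemma}

\begin{proof}
Set $e = B - 2Q$, $\boR_z = \boR(Q - z, B + 4z)$ and $\tilde P = (B + 4z) \partial_x - \frac12 B'$. If $\psi'' = (Q - z) \psi$, then $(\partial_x^2 - Q + z) \tilde P \psi = (\partial_\tau Q - \boR_z) \psi$. Hence $\Xi = \partial_\tau D - \tilde P_1 D - \tilde P_2 D$ solves $(\partial^2 - Q + z) \Xi = \boR_z D$ in the variable $x_2$. Since $D = x_2 - x_1 + O(|x_2 - x_1|^3)$, it vanishes to second order on the diagonal. By \eqref{galileo},
$$\Xi(x_1, x_2) = \int_{x_1}^{x_2} \Sigma\, (g_1' + g_2 + 2 z e')\, dx, \qquad \Sigma(x) = D(x_1, x) D(x, x_2).$$
On the other hand, $(\tilde P - P) \psi = \frac32 e \psi' - \frac12 (e \psi)'$, and \eqref{delta} gives
\begin{align*}
e \psi & = (S \psi)' - S \psi' + g_3 \psi,\\
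e \psi' & = (S \psi' - g_4 \psi)' + (g_3 + g_4) \psi' + (z S - g_5) \psi.
\end{align*}
These formulae only involve the $C^1$-norm of $\psi$, and they bound $(\tilde P_i - P_i) D$. As $\Sigma$ vanishes at $x_1$ and $x_2$, an integration by parts reduces the estimate of $\Xi$ to that of $\int e \Sigma'$. This integral is treated like $e \psi'$, because $\Sigma'' - 2 (Q - z) \Sigma$ is a product of first derivatives of $D$.
\end{proof}

\begin{lemma}
\label{ascoli}
There exists $L$, depending only on $|J|$, with the following property. Let $A > 0$, and let $J'$ be a compact interval in the interior of $J$. Consider the real functions $w'$ which are Lax solutions, or $1$-solutions on $J \times I$, and satisfy
\begin{equation}
\label{expo}
\int_I \exp \big( L [w(\cdot, \tau)]_J \big) d\tau \leq A.
\end{equation}
Their primitives, normalized to vanish at a given point of $J'$, form a bounded and equicontinuous family on $J' \times I$.
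\end{lemma}

\begin{proof}
Take $z = 0$. The function $\psi' - w \psi$ is Lipschitz, so that \eqref{P} and Lemma \ref{consistency} give
$$\| D \|_{C^{4/3}(J^2)} + \| \partial_\tau D \|_{W^{-2, \infty}(J^2)} \leq C \exp (C [w]_J).$$
For $L = 40 C$, the left-hand side is bounded in $L^{40}(I)$. Cut off $D$ inside $J^2$, and let $d_K$ be the Littlewood-Paley block of its gradient at frequency $K$. Then $d_K$ is $O(K^{-1/3})$ in $L^{40}(I, L^\infty)$, and $O(K^3)$ in $W^{1, 40}(I, L^\infty)$. By interpolation,
$$\| d_K \|_{C^{1/40}(I, L^\infty)} \leq C K^{-\frac13 \cdot \frac{19}{20} + \frac{3}{20}} = C K^{-1/6}.$$
Thus $\nabla D$ is bounded in a H\"older space of $(x_1, x_2, \tau)$, locally inside $J^2$. Since $\partial_2 D = 1$ on the diagonal, there is a uniform $h > 0$ such that $\partial_2 D \geq 1/2$ for $x_1$ near $J'$ and $0 \leq x_2 - x_1 \leq 2h$. On $[x_1 + h, x_1 + 2h]$, we have $w' = m' + m^2$ with $m = \partial_2 D/D$. We conclude by covering $J'$ with such intervals.
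\end{proof}

\begin{lemma}
\label{random}
Let $w'$ be a random Lax solution such that $\| w(x + h, \tau) - w(x, \tau) \|_p \leq C \sqrt{p h}$ for all $x$, $\tau$, $h > 0$ and $p \geq 2$. Then $w'$ is almost surely admissible.
\end{lemma}

\begin{proof}
Kolmogorov's criterion gives $\| [w(\cdot, \tau)]_J \|_p \leq C \sqrt p$. The expectation of the integral in \eqref{expo} is therefore bounded, uniformly over the translates of $J$. By Lemma \ref{ascoli}, the suprema in \eqref{A1} are bounded in probability, uniformly in $n$, and \eqref{A1} follows from Fatou's lemma. Next, let $4^{-n} S_n$ be the left-hand side of \eqref{A2} for $\delta = 2^{-n}$. Since $\| S_n \|_2 \leq C$, the series $\sum S_n^2/n^2$ converges almost surely. Hence $S_n = o(n)$, which implies \eqref{A2} by monotonicity.
\end{proof}

\subsection{Proof of Theorem \ref{unique}}

In the first three steps, $q = w'$ is an admissible solution, and $I$ is an interval containing $0$.

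\medskip
\noindent\textbf{Step 1.} \emph{Every solution to \eqref{schr} at time $0$ extends uniquely to a continuous family of solutions to \eqref{schr} such that $\partial_\tau \psi = P \psi$. The extension is entire in $z$, and for $a \in \R$ and $\tau \in I$,}
\begin{equation}
\label{growth}
|\psi(a, \tau)| + |\psi'(a, \tau)| \leq \exp \big( C_I (1 + M_a + |z|^{1/2})^3 \big) \| \psi(\cdot, 0) \|_{L^2(a, a+1)},
\end{equation}
\emph{where $M_a = \sup_{\tau \in I} \osc_{[a, a+1]} w(\cdot, \tau)$.}

\medskip
Normalize $w$ by $w(a, \tau) = 0$. Let $|z| < R$ and $\delta = c (1 + M_a + R^{1/2})^{-1}$. For small $c$, we have $|\partial_2 D - 1| \leq 1/2$ on $[a, a + 3\delta]^2$. Let $\phi_1$ and $\phi_2$ be non-negative bump functions of integral one at scale $\delta$, supported in $[a, a + \delta]$ and $[a + 2\delta, a + 3\delta]$. The functions $y_i(x) = \int \phi_i(x_1) D(x_1, x) dx_1$ solve \eqref{schr}. Since $D$ is antisymmetric,
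$$\langle y_i, \phi_i \rangle = 0, \qquad \langle y_1, \phi_2 \rangle = - \langle y_2, \phi_1 \rangle \equiv \Delta, \qquad |\Delta| \geq \delta/2.$$
Every solution to \eqref{schr} is therefore given by
\begin{equation}
\label{coord}
\psi = \Delta^{-1} \big( \langle \psi, \phi_2 \rangle y_1 - \langle \psi, \phi_1 \rangle y_2 \big).
\end{equation}
Testing \eqref{lax} against $\phi_i(x_1)$, we get $\partial_\tau y_i - P y_i = \langle P_1 D, \phi_i \rangle$. By \eqref{P}, the right-hand side solves \eqref{schr}, and it is $O(\delta^{-2})$ on $[a, a + 3\delta]$. It is thus equal to $\sum_l A_{il} y_l$, where $A = O(\delta^{-3})$ is continuous in $\tau$ and holomorphic in $z$. The extension is $\psi = \sum c_i y_i$, with $\partial_\tau c + A^{\mathsf T} c = 0$, and it satisfies \eqref{growth}. For any extension, \eqref{coord} shows that the two numbers $\langle \psi, \phi_i \rangle$ solve a linear differential system. This gives uniqueness, and in particular independence of $a$, $R$ and $I$.

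\medskip
We now assume that $\arg z \in \{ \pi/4, 3\pi/4 \}$, and write $z = - \kappa^2$, with $\Re \kappa \geq |\kappa|/3$ and $\Im \kappa \leq - |\kappa|/3$. Solutions to \eqref{schr} satisfy $(\Im \overline\psi \psi')' = - \Im z\, |\psi|^2$. By Weyl's nested discs argument, there exist non-trivial solutions $\psi_\pm(\cdot, 0)$ which are square integrable near $\pm \infty$. We extend them by Step 1. In view of \eqref{A1} and \eqref{growth}, their Cauchy data at time $\tau$ tend to zero along a sequence going to $\pm \infty$. Hence
$$\Im \big( \overline{\psi_\pm} \psi_\pm' \big)(x, \tau) = \Im z \int_x^{\pm \infty} |\psi_\pm(\cdot, \tau)|^2.$$
It follows that $\psi_\pm$ never vanish, and that $m_\pm = \psi_\pm'/\psi_\pm$ satisfy $\pm \Im m_\pm > 0$. We normalize them by $\psi_\pm(0, 0) = 1$.

\medskip
\noindent\textbf{Step 2.} \emph{As $|\kappa| \to \infty$, locally uniformly in $(x, \tau)$,}
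\begin{equation}
\label{weyl}
p \equiv m_+ + \kappa = - 2 \kappa \int_0^1 e^{-2 \kappa h} \big( w(x + h) - w(x) \big) dh + O(|\kappa|^{-1}).
\end{equation}

Fix $b > 1$. The function $f_+ = \exp( - \kappa x + \int_0^x \tilde p)$ solves \eqref{schr} on $[-b, b]$ if
$$\tilde p(x) = - \int_x^b e^{-2 \kappa (x_1 - x)} dw(x_1) + \int_x^b e^{-2 \kappa (x_1 - x)} \tilde p(x_1)^2 dx_1.$$
After an integration by parts, the first term is bounded. For $x \leq b - 1$, it differs from the main term of \eqref{weyl} by an exponentially small amount. For large $|\kappa|$, a contraction argument provides a solution $\tilde p$ for which the second term is $O(|\kappa|^{-1})$. Symmetrically, there is a solution $f_-$ with $f_-'/f_- = \kappa + O(1)$ on $[-b, b]$. Since $\Im m_+ > 0$, we have $|m_+ - f_-'/f_-| \geq c |\kappa|$. Thus $\psi_+$ is a multiple of $f_+ + \lambda f_-$, where
$$\Big| \frac{\lambda f_-}{f_+} \Big|(b) = \Big| \frac{m_+ - f_+'/f_+}{m_+ - f_-'/f_-} \Big|(b) \leq C.$$
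The ratio $\lambda f_-/f_+$ is then exponentially small on $[-b, b-1]$, and \eqref{weyl} follows.

\medskip
\noindent\textbf{Step 3.} \emph{For fixed $(x, \tau)$, we have $|\psi_\pm(x, \tau)| \leq |\kappa|^{o(1)} \big| e^{\mp (\kappa x - 4 \kappa^3 \tau)} \big|$.}

\medskip
By symmetry, we only consider $\psi_+ = e^{- \kappa x + 4 \kappa^3 \tau} \zeta$. We have $\zeta' = p \zeta$, and the equation $\partial_\tau \psi_+ = P \psi_+$ reads
\begin{equation}
\label{amplitude}
\partial_\tau \zeta = - \zeta''' + \frac32 (p^2 \zeta)' + \Big( \frac32 p^3 - 6 \kappa p^2 \Big) \zeta.
\end{equation}
Indeed, for smooth $w$, we have $P \psi = (- m'' + 2 m^3 + 6 z m) \psi$ with $m = \psi'/\psi$. This gives the right-hand side of \eqref{amplitude}, and the resulting identity at fixed time extends to continuous $w$ by density.

Since $w$ is continuous, \eqref{weyl} shows that $p \to 0$ locally uniformly. Let $\phi \in C_c^\infty(0, 1)$ have integral one. Then $\zeta/\langle \zeta, \phi \rangle \to 1$ locally uniformly, and \eqref{amplitude} yields
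$$\big| \partial_\tau \langle \zeta, \phi \rangle \big| \leq C \Big( 1 + |\kappa| \int_0^1 |p|^2 \Big) |\langle \zeta, \phi \rangle|.$$
By \eqref{weyl}, the Cauchy-Schwarz inequality and \eqref{A2},
$$|\kappa| \int_I \int_0^1 |p|^2 \leq C + C |\kappa|^2 \int_0^1 e^{- c |\kappa| h} \int_I \int_0^1 |w(x + h) - w(x)|^2 dx\, d\tau\, dh = o(\log |\kappa|).$$
The claim follows from Gronwall's lemma.

\medskip
\noindent\textbf{Step 4.} \emph{Conclusion.}

\medskip
Let $q$ and $\tilde q$ be admissible solutions with the same datum. Consider the solutions to \eqref{schr} at time $0$ with Cauchy data $(1, 0)$ and $(0, 1)$ at the origin. Denote their extensions by $\psi_1, \psi_2$ for $q$, and by $\tilde \psi_1, \tilde \psi_2$ for $\tilde q$. We also use the same $\psi_\pm(\cdot, 0)$ for both solutions. For fixed $(x, \tau)$, the function
$$\mathcal{E}(z) = \big( \psi_1 \tilde \psi_2 - \psi_2 \tilde \psi_1 \big)(x, \tau)$$
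is entire of order at most $3/2$, by \eqref{growth}. On the two rays considered above, Steps 2 and 3 give
$$|\mathcal{E}(z)| = \frac{|\psi_+ \tilde \psi_- - \psi_- \tilde \psi_+|(x, \tau)}{|m_- - m_+|(0, 0)} \leq |\kappa|^{-1 + o(1)}.$$
As $\mathcal{E}$ is real on $\R$, the same holds on the conjugate rays. These four rays bound sectors of opening $\pi/2 < 2\pi/3$. By the Phragm\'en-Lindel\"of and Liouville theorems, $\mathcal{E} = 0$. At time $\tau$, we thus have $(\tilde \psi_1, \tilde \psi_2) = \lambda(x) (\psi_1, \psi_2)$ for some $C^1$ function $\lambda$. Both Wronskians are non-zero constants, so $\lambda$ is constant, and $\tilde q(\cdot, \tau) = q(\cdot, \tau)$. \qed

\subsection{Proof of Proposition \ref{known}}

Smooth solutions are $0$-solutions, hence Lax solutions by Lemma \ref{consistency}. The solutions of \cite{Bo93} are limits of smooth ones in $C(\R, L^2(\R))$, so they are Lax solutions too. They satisfy $|w(x + h, \tau) - w(x, \tau)| \leq C |h|^{1/2}$, which implies \eqref{A1} and \eqref{A2}.

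We use the following facts about the solutions of \cite{KMV} (see Section 7 there, in particular Corollary 7.4; any intensity of the noise is reached by scaling). For each $\tau$, $q(\cdot, \tau)$ is a white noise. Moreover, there is a non-real $z$ for which the diagonal Green function $g$ of $- \partial_x^2 + q - z$ almost surely satisfies
$$\varrho \equiv \frac{1}{2 g} \in C(\R, H^1_{\rm loc}(\R)), \qquad \partial_\tau \varrho = \big( (2 q + 4 z) \varrho \big)'.$$
Since $g$ is a product of two solutions to \eqref{schr} with Wronskian one, $\varrho$ does not vanish, and
\begin{equation}
\label{green}
q = z + \varrho^2 - \Big( \frac{\varrho'}{2 \varrho} \Big)' + \Big( \frac{\varrho'}{2 \varrho} \Big)^2, \qquad (2 q + 4 z) \varrho = - \varrho'' + \frac{3 (\varrho')^2}{2 \varrho} + 2 \varrho^3 + 6 z \varrho.
\end{equation}

By Fubini's theorem, $w \in L^p(I, C^{1/3}(J))$ almost surely, for all $p < \infty$. Integrating the first identity in \eqref{green}, we obtain that $\varrho'$ is in $L^p(I, L^\infty(J))$, and then in $L^p(I, C^{1/3}(J))$. Moreover, $\partial_\tau \varrho \in L^p(I, W^{-2, \infty}(J))$. The interpolation in Lemma \ref{ascoli} shows that $\varrho'$ is jointly continuous, so that $q \in C(\R, \boX)$.

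Denote by a subscript $h$ the mollification in $(x, \tau)$ at scale $h$. On a given rectangle, define $Q$ from $\varrho_h$ by the first formula in \eqref{green}, and define $B$ by $(B + 4z) \varrho_h = ((2q + 4z) \varrho)_h$. As $h \to 0$, the primitive of $Q$ tends uniformly to $w$. We also have $B - 2Q \to 0$ uniformly, since the terms $\varrho_h''$ cancel. There exists $Z$ such that $Z' = \varrho_h$ and $\partial_\tau Z = (B + 4z) \varrho_h$. For the constant pair $(1, 0)$, identity \eqref{covariance} is algebraic, so it holds for complex $Z$. It gives $\boR(Q - z, B + 4z) = 0$. By \eqref{galileo}, $Q$ is an $o(1)$-solution, with $S = 0$. Hence $q$ is a Lax solution by Lemma \ref{consistency}, and it is admissible by Lemma \ref{random}. \qed

\section{A normal form in the transonic limit}
\label{Normalform}

In this section, we assume \eqref{H1} and \eqref{H2}. We use the microscopic variables
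$$y = \x + \sqrt2\, t = \frac{x}{\eps}, \qquad s = \frac{t}{2 \sqrt2} = \frac{\tau}{\eps^3}.$$
Primes and the expression $\boR$ now refer to $(y, s)$.

For a random field $g$, we write $g = \boO(\delta)$ if the supremum of $|g|$ on any unit square is bounded by $C_p \delta$ in every $L^p(\PP)$. We write $g = \boO_a(\delta)$ if its inhomogeneous Littlewood-Paley blocks in $y$ are $\boO(\delta K^{-a})$, $K \geq 1$. For $0 < a < 1$, this means that $g = \boO(\delta)$ and $g(\cdot + h) - g = \boO(\delta |h|^a)$, so that such bounds can be multiplied. We identify Fourier multipliers with their symbols. A multiplier has order $d$ if $|\partial^n m(k)| \leq C_n \langle k \rangle^{d - n}$ for all $n$, and it then maps $\boO_a(\delta)$ to $\boO_{a - d}(\delta)$.

We write $g \prec \delta$ if, for all $\eta, n > 0$, we have $|g| \leq \eps^{-\eta} \delta$ on the square $|y|, |s| \leq \eps^{-n}$ with probability tending to one. By Markov's inequality and a union bound, $g = \boO(\delta)$ implies $g \prec \delta$. Using a fine grid, we obtain the same conclusion when $\delta$ is a power of $\eps$ and
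\begin{equation}
\label{grid}
\sup_{y, s} \| g(y, s) \|_p \leq C_p \delta \ \text{ for all } p, \qquad \nabla g = \boO(\eps^{-C}).
\end{equation}

Finally, we fix $\theta = 1/10$ and an even real function $\chi \in C_c^\infty(\R)$, equal to $1$ near $0$. We set
$$\Lambda(k) = \sqrt{1 + k^2/2}, \qquad \omega(k) = k \Lambda(k), \qquad \Omega_j(k) = 4 (j \omega(k) - k) \quad (j = \pm).$$
Note that $\Omega_+ = 2 k^3/(1 + \Lambda)$ and $\Omega_- = - 4 k (1 + \Lambda)$.

\subsection{Equations for the sound waves}

Let $u = (u_+, u_-)$. A \emph{form} of degree $n$ is a sum, over $\bj \in \{ \pm \}^n$, of $n$-linear Fourier multipliers applied to $(u_{j_1}, \ldots, u_{j_n})$. Its symbols $m_\bj(k_1, \ldots, k_n)$ do not depend on $\eps$, and we take them symmetric under permutations of the pairs $(j_i, k_i)$. The form is \emph{even} or \emph{odd} if they are so under the simultaneous change of sign of all the $k_i$. It is \emph{elementary} if it is a finite sum of compositions of pointwise products and of multipliers of order $0$.

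\begin{lemma}
\label{sound}
There exist real fields $u_\pm = \boO_\theta(\sigma)$, band-limited in $y$ and $C^1$ in $s$, such that
\begin{equation}
\label{system}
\partial_s u_j = i \Omega_j u_j + N_j^{(2)}(u) + N_j^{(3)}(u) + \boO_{\theta - 1}(\sigma^4),
\end{equation}
where $\Lambda^{-1} N_j^{(n)}$ is a real, odd and elementary form of degree $n$. Modulo a form whose symbols vanish to third order at the origin,
\begin{equation}
\label{longwave}
N_+^{(2)}(u) = \big( 3 \Gamma u_+^2 + \gamma u_+ u_- + 3 \Gamma u_-^2 \big)', \qquad \gamma = 2 f''(1) - 2.
\end{equation}
Moreover, $|\Psi| - 1 \prec \sigma$, and
\begin{equation}
\label{physical}
u_j = \frac{\rho - 1}{2} - \frac{j}{\sqrt2} \Pi + \partial_y \boO(\sigma) + \boO(\sigma^2).
\end{equation}
The same formula holds with $\varphi'$ instead of $\Pi$, the errors being then understood in the sense of $\prec$.
\end{lemma}

\begin{proof}
Let $\Psi_h$ be the mollification of $\Psi$ in $\x$ at scale $h \leq 1$. By \eqref{H1} and \eqref{NLS}, we have $\| \Psi_h - \Psi \|_p \leq C_p \sigma h^{1/2}$ and $\| \partial_t \Psi_h \|_p \leq C_p \sigma h^{-3/2}$. Therefore,
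\begin{equation}
\label{holder}
\| \Psi(\x, t + h^2) - \Psi(\x, t) \|_p \leq C_p \sigma h^{1/2}.
\end{equation}
Since $2 \theta < 1/4$, Kolmogorov's criterion gives $|\Psi| - 1 = \boO(\sigma)$ and $\Psi' = \boO_{2\theta - 1}(\sigma)$.

The function $\Psi$ is too rough for the hydrodynamic form of \eqref{NLS}. We use instead that of $\Phi = \Lambda^{-2} \Psi$. This function solves $i \partial_t \Phi + \Phi'' = \Lambda^{-2} (f(\rho) \Psi)$, and satisfies $|\Phi| - 1 = \boO(\sigma)$ and $\Phi' = \boO_{1 + 2\theta}(\sigma)$. Let $\zeta = \zeta_0(|\Phi|)$, where $\zeta_0 \in C_c^\infty(\frac12, 2)$ equals $1$ near $1$, and set
$$\alpha = \zeta \log |\Phi|, \quad v = \zeta \Im \frac{\Phi'}{\Phi}, \quad G = \frac{\zeta}{\Phi} \Lambda^{-2} \big( f(\rho) \Psi \big), \quad V = \alpha' + i v, \quad H = \frac{V' + V^2}{2}.$$
Then $\alpha, G = \boO_{2 + 2\theta}(\sigma)$ and $v = \boO_{1 + 2\theta}(\sigma)$. Where $\zeta$ is locally equal to $1$, we have $V = \Phi'/\Phi$ and $\Psi = (1 - H) \Phi$, as well as
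\begin{gather}
\label{madelung}
\partial_t \alpha = - \Im (2H - G), \qquad \partial_t v = \big( \Re (2H - G) \big)',\\
\label{G}
\Lambda^2 G = (1 - H) f \big( e^{2\alpha} |1 - H|^2 \big) + H G + V G'.
\end{gather}
The probability that $\zeta \neq 1$ somewhere in a given unit square is $O(\sigma^n)$ for every $n$. Hence these identities hold everywhere, up to errors $\boO(\sigma^n)$, and $\partial_y \boO(\sigma^n)$ in the equation for $v$.

Set $\tilde u_j = \Lambda^2 \alpha - j \Lambda v/\sqrt2 = \boO_{2\theta}(\sigma)$. The fields $\alpha$, $V$ and $V'$ are elementary linear forms in $\tilde u$. Iterating \eqref{G}, we obtain
$$G = 2 \alpha + G^{(2)} + G^{(3)} + \boO_{2}(\sigma^4),$$
where $\Lambda^2 G^{(n)}$ is elementary of degree $n$. The form $\Lambda (V^2) = \Lambda^{-1} (V^2 - (V V')')$ is elementary too. The linear part of \eqref{madelung} is $\partial_t \alpha = - v'$, $\partial_t v = - 2 \Lambda^2 \alpha'$, that is $\partial_s \tilde u_j = i \Omega_j \tilde u_j$. The nonlinear part of $\partial_s \tilde u_j$ is obtained by applying multipliers of order $2$ to the real and imaginary parts of $V^2 - G + 2\alpha$. Thus $\tilde u$ satisfies \eqref{system}, with $\Lambda^{-1} N_j^{(n)}$ elementary, up to the errors due to $\zeta$.

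We now set $u_j = \chi(\sigma^{20} k) \tilde u_j$. After this truncation, the errors due to $\zeta$ are $\boO_{\theta - 1}(\sigma^4)$, since $n$ is arbitrary. The multiplier $1 - \chi(\sigma^{20} k)$ maps $\boO_{2\theta}(\delta)$ to $\boO_\theta(\sigma^2 \delta)$, so that \eqref{system} holds for $u$.

When $u$ is replaced by $u(-y)$, the fields $V$, $H$ and $G^{(n)}$ become $- \overline{V}(-y)$, $\overline{H}(-y)$ and $\overline{G^{(n)}}(-y)$. By \eqref{madelung}, the forms $N_j^{(n)}$ are odd. If we drop the terms with two derivatives or more, \eqref{G} gives
$$G^{(2)} = v^2 + 2 (1 + f''(1)) \alpha^2 + 2 i v \alpha'.$$
To this order, $\partial_t \alpha$ has no quadratic part, and $N_+^{(2)} = 4 (v^2 + (1 + f''(1)) \alpha^2)'$, with $\alpha = (u_+ + u_-)/2$ and $v = (u_- - u_+)/\sqrt2$. This is \eqref{longwave}.

Finally, we have $\rho - 1 = 2 \Lambda^2 \alpha + \boO(\sigma^2)$ and $\Lambda v = v + \partial_y \boO(\sigma)$. Where $\zeta = 1$ and $|H| \leq 1/2$, we have $\varphi' = v + (\arg (1 - H))'$. It follows that
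$$\Pi(y) = \int_y^{y+1} (v - \Im H') + \boO(\sigma^2) = v + \partial_y \boO(\sigma) + \boO(\sigma^2),$$
which gives the last two assertions.
\end{proof}

\subsection{The homological equations}

We denote by $k = k_1 + \cdots + k_n$ the output frequency. Let $\boM_n^d$ be the class of forms whose symbols are restrictions of smooth functions $m(k; k_1, \ldots, k_n)$, compactly supported in $k$, such that
\begin{equation}
\label{symbol}
\big| \partial_k^{b_0} \partial_{k_1}^{b_1} \cdots \partial_{k_n}^{b_n} m \big| \leq C_b \big( \max_i \langle k_i \rangle \big)^d \prod_i \langle k_i \rangle^{- b_i}.
\end{equation}
This class is stable under $\partial_y$. Once localized to dyadic regions $\langle k_i \rangle \sim K_i$, such a function has an inverse Fourier transform of size $O(\max K_i^d)$ in $L^1(\R^{n+1})$. We may then sum over the $K_i$ by the Minkowski and H\"older inequalities. This shows that a form in $\boM_n^0$ maps fields $\boO_\theta(\delta_i)$ to $\boO(\delta_1 \cdots \delta_n)$. For a form in $\boM_n^{-1}$, the same is true if one of the fields is only $\boO_{\theta - 1}(\delta_i)$.

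We denote by $\boL$ the derivative of forms along the linear part of \eqref{system}. It multiplies the symbols by $i \Omega_\bj$, where $\Omega_\bj = \sum_i \Omega_{j_i}(k_i)$. In the next two lemmas, the solutions can be taken real when $R$ is real, by taking real parts.

\begin{lemma}
\label{quadratic}
Let $R \in \boM_2^0$ be odd, with symbols $m_\bj$. There exist even forms $A \in \boM_2^{-1}$ and $\tilde A \in \boM_2^0$ such that $R = \boL A + \tilde A'$. We may take $A = 0$ if $R$ only depends on $u_+$. If
\begin{equation}
\label{obstruction}
\partial_{k_1} m_{++}(0, 0) = \partial_{k_1} m_{+-}(0, 0) = 0,
\end{equation}
then there also exist even forms in the same classes such that $R = \boL A + \tilde A'''$.
\end{lemma}

\begin{proof}
Assume first that $j_1 = j_2 = j$, and write $k_{1, 2} = k/2 \pm \xi$. The symbol $m$ has order $0$ in $\xi$. Being symmetric and odd, it is even in $\xi$ and odd in $k$. In particular, it is divisible by $k$, which gives the first assertions. For the last one, set $m_0(\xi) = \partial_k m|_{k = 0}$, and observe that
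$$\Omega_\bj = \int_{-k/2}^{k/2} \Omega_j'(\xi + \eta)\, d\eta$$
is odd in $k$, and has order $1$ in $\xi$. We have $- \Omega_-'(\xi) \geq c \langle \xi \rangle$ and $\Omega_+'(\xi) \geq c \xi^2/\langle \xi \rangle$. For $j = +$, the even function $m_0$ vanishes at $0$ by \eqref{obstruction}. In both cases, $a = \chi(k) m_0(\xi)/(i \Omega_j'(\xi))$ is therefore a smooth even symbol of order $-1$. The symbol $m - i \Omega_\bj a$ has order $0$, is odd in $k$, and its derivative in $k$ vanishes at $k = 0$. It is thus divisible by $k^3$.

For $\bj = (+, -)$, we use the coordinates $(k, k_2)$. We have
$$\Omega_\bj - \Omega_+(k) = - 4 k_2 e, \qquad e = \Lambda(k_2) + \int_0^1 \omega'(k - \eta k_2)\, d\eta \geq \Lambda(k_2),$$
and $e$ has order $1$ in $k_2$, since the left-hand side has order $2$. Set $m_0(k) = m|_{k_2 = 0}$. The symbol $a = i (m - \chi(k_2) m_0(k))/(4 k_2 e)$ is smooth, even and of order $-2$, and
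$$m - i \Omega_\bj a = \chi(k_2) m_0(k) - i \Omega_+(k) a.$$
The function $\Omega_+$ is divisible by $k^3$. The odd function $m_0$ is divisible by $k$, and by $k^3$ under \eqref{obstruction}.
\end{proof}

\begin{lemma}
\label{cubic}
Let $R \in \boM_3^0$ be odd. There exist $A \in \boM_3^{-1}$ and $\tilde A \in \boM_3^0$ such that $R = \boL A + \tilde A'$.
\end{lemma}

\begin{proof}
We first work on the plane $k = 0$, where $\Omega_\bj = 4 \sum j_i \omega(k_i)$. The numbers $|k_i|$ can be ordered as $a \leq b \leq a + b$. For any choice of signs,
\begin{equation}
\label{nonres}
|\Omega_\bj| \geq 4 \big( \omega(a + b) - \omega(a) - \omega(b) \big) \geq 4 a \big( \Lambda(a + b) - \Lambda(a) \big) \geq \frac{c\, a b^2}{\langle b \rangle}.
\end{equation}
If $j_2 = j_3$, then $m_\bj(0, \xi, -\xi) = m_\bj(0, -\xi, \xi) = - m_\bj(0, \xi, -\xi)$. Hence $m_\bj$ is divisible by $k_1$. So is $\Omega_\bj$, since
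$$\Omega_\bj = 4 k_1 e, \qquad e = j_1 \Lambda(k_1) - j_2 \int_0^1 \omega'(k_2 + \eta k_1)\, d\eta.$$
It follows that $m_\bj/\Omega_\bj$ is smooth on the plane. Indeed, if the signs are not all equal, we may assume that $j_1 \neq j_2 = j_3$, and then $e$ does not vanish. If they are all equal, both $m_\bj$ and $\Omega_\bj$ are divisible by $k_1 k_2 k_3$, and $\Omega_\bj/(k_1 k_2 k_3)$ does not vanish by \eqref{nonres}.

We next estimate this quotient at large frequencies. By symmetry, it suffices to consider, for arbitrary signs, the region $\langle k_1 \rangle \leq \frac32 \min (\langle k_2 \rangle, \langle k_3 \rangle)$. There, $k_2$ and $k_1 + k_2$ have the same sign and a comparable size $K$. We use the coordinates $(k_1, k_2)$, and count orders as in \eqref{symbol}. If $j_2 = j_3$, then $m_\bj/k_1$ has order $0$, while $e$ has order $1$, and $|e| \geq c K$ by \eqref{nonres}. If $j_2 \neq j_3$, then $\Omega_\bj$ has order $2$, and $|\Omega_\bj| \geq c K^2$. This last bound is clear for $|k_1| \ll K$, and follows from \eqref{nonres} otherwise. In both cases, $m_\bj/\Omega_\bj$ has order $-1$.

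To leave the plane, we split $m_\bj$ into a compactly supported piece and three pieces supported in regions of the above type. At large frequencies, we use cut-offs which are smooth functions of the ratios $\langle k_i \rangle/\langle k_l \rangle$, so that \eqref{symbol} is preserved. Let $m$ be the compact piece, or the piece in the region above. In the coordinates $(k, k_1, k_2)$, set $a = \chi(k) (m/i \Omega_\bj)|_{k = 0}$. This symbol has order $-1$, and
$$m - i \Omega_\bj a = \big( m - \chi(k)\, m|_{k = 0} \big) - i \big( \Omega_{j_3}(k_3) - \Omega_{j_3}(k_3 - k) \big) a.$$
Each term on the right is the product of $k$ and of a symbol of order $0$. We conclude by summing the pieces and symmetrizing.
\end{proof}

\subsection{Proof of Proposition \ref{normal}}

\noindent\textbf{Step 1.} \emph{Construction of an approximate Lax pair.}

\medskip
We introduce the even linear forms
$$Y_1 = - \frac{\chi u_-}{4 (1 + \Lambda)}, \qquad Q_1 = \Gamma \chi u_+ - \frac{\gamma}{2} Y_1'', \qquad B_1 = \frac{4 \Gamma}{1 + \Lambda} \chi u_+ + \gamma \chi u_-.$$
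They satisfy $\boL Y_1 = (\chi u_-)'$ and $\boL Q_1 + \frac12 B_1''' = 0$. By \eqref{system}, the quadratic part of $\boR(Q_1, B_1)$ is the odd form
$$R_2 = Q_1(N^{(2)}) - 2 Q_1 B_1' - Q_1' B_1 \in \boM_2^0.$$
In view of \eqref{longwave}, its terms with only one derivative are
\begin{multline*}
\Gamma \big( 3 \Gamma u_+^2 + \gamma u_+ u_- + 3 \Gamma u_-^2 \big)' - 2 \Gamma u_+ (2 \Gamma u_+ + \gamma u_-)' - \Gamma u_+' (2 \Gamma u_+ + \gamma u_-)\\
= - \Gamma \gamma u_+ u_-' + 6 \Gamma^2 u_- u_-'.
\end{multline*}
None of them contains $u_+'$, so that \eqref{obstruction} holds. Lemma \ref{quadratic} provides even forms $Q_2 \in \boM_2^{-1}$ and $B_2 \in \boM_2^0$ with $R_2 + \boL Q_2 + \frac12 B_2''' = 0$. The cubic part of $\boR(Q_1 + Q_2, B_1 + B_2)$ is then the odd form
$$R_3 = Q_1(N^{(3)}) + 2 Q_2(u, N^{(2)}) - 2 Q_1 B_2' - Q_1' B_2 - 2 Q_2 B_1' - Q_2' B_1.$$
It belongs to $\boM_3^0$. To see this, we write each partial sum of frequencies, such as $k_2 + k_3$, in the form $k - k_1$, and note that the order $-1$ of $Q_2$ compensates the factor $\Lambda$ in $N^{(2)}$. By Lemma \ref{cubic}, there is $Q_3 \in \boM_3^{-1}$ such that $R_3 + \boL Q_3$ is the derivative of a form in $\boM_3^0$.

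Set $Q = Q_1 + Q_2 + Q_3$ and $B = B_1 + B_2$. The other terms of $\boR(Q, B)$ are products of total degree at least four, or are obtained by inserting in $Q_n$ one field of size $\boO_{\theta - 1}(\sigma^{5 - n})$. Hence
\begin{equation}
\label{residual}
\boR(Q, B) = r_1' + r_0, \qquad r_1 = \boO(\sigma^3), \quad r_0 = \boO(\sigma^4).
\end{equation}

\noindent\textbf{Step 2.} \emph{Removal of the opposite wave.}

\medskip
We apply the first part of Lemma \ref{quadratic} to the odd form $Y_1(N^{(2)})$. This gives $Y_2 \in \boM_2^{-1}$ such that $Y = Y_1 + Y_2$ satisfies
\begin{equation}
\label{Y}
\partial_s Y = \big( \chi u_- + \boO(\sigma^2) \big)' + \boO(\sigma^3).
\end{equation}
Let $\ell = 1/\sigma$, let $\mathcal{A} g$ be the mean value of $g$ on $[y, y + \ell]$, and set
$$X(y, s) = \gamma \int_0^\ell \Big( 1 - \frac{h}{\ell} \Big) Y(y + h, s)\, dh = \frac{\gamma}{\ell} \int_0^\ell \Big( \int_y^{y + h} Y \Big) dh.$$
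Then $X' = - \gamma (Y - \mathcal{A} Y)$. Using \eqref{Y}, we obtain
\begin{equation}
\label{X}
X', X'' = \boO(\sigma), \quad X''' = - \gamma Y_1'' + \boO(\sigma^2), \quad \partial_s X = - \gamma \chi u_- + \gamma \mathcal{A} \chi u_- + \boO(\sigma^2).
\end{equation}
For $m \in C_c^\infty(\R)$, we have $m u_j = m(0) u_j + \partial_y \boO(\sigma)$. By \eqref{physical}, estimate \eqref{H2} therefore holds for $g = \chi u_\pm$ and for $g = Y$. The integrals of these fields over intervals of length at most $\ell$ are $O(\sigma^{1/2})$ in every $L^p(\PP)$. In view of \eqref{grid}, we deduce that
\begin{equation}
\label{small}
X \prec \sigma^{1/2}, \qquad \mathcal{A} \chi u_- \prec \sigma^{3/2}.
\end{equation}

With probability tending to one, $Z = y + X$ is a diffeomorphism in $y$ on the squares $|y|, |s| \leq \eps^{-n}$. Set $\tilde Q = Z^* Q$ and $\tilde B = (B \circ Z + \partial_s Z)/Z'$. By \eqref{X} and \eqref{small}, the fields $\tilde Q$ and $\tilde B$ are equal to $Q_1 - \frac12 X'''$ and $B_1 + \partial_s X$, up to errors $\prec \sigma^{3/2}$. The terms containing $u_-$ cancel, so that
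\begin{equation}
\label{tilde}
\tilde Q - \Gamma \chi u_+ \prec \sigma^{3/2}, \qquad \tilde B - \frac{4 \Gamma}{1 + \Lambda} \chi u_+ \prec \sigma^{3/2}.
\end{equation}
By \eqref{covariance} and \eqref{residual}, we have $\boR(\tilde Q, \tilde B) = \tilde r_1' + \tilde r_0$, where
$$\tilde r_1 = Z'\, r_1 \circ Z \prec \sigma^3, \qquad \tilde r_0 = (Z')^2\, r_0 \circ Z - X''\, r_1 \circ Z \prec \sigma^4.$$

\noindent\textbf{Step 3.} \emph{Return to the slow variables.}

\medskip
Let $S_1$ be the odd linear form such that $S_1' = 2 \Gamma \big( \frac{2}{1 + \Lambda} - 1 \big) \chi u_+$. Its symbol is smooth, so that $S_1 = \boO(\sigma)$. The product $S_1\, \chi u_+$ is an odd quadratic form in $u_+$, and is therefore $\partial_y \boO(\sigma^2)$ by Lemma \ref{quadratic}. We consider
$$Q_\eps = \eps^{-2} \tilde Q, \qquad B_\eps = \eps^{-2} \tilde B, \qquad S_\eps = \eps^{-1} S_1$$
as functions of $(x, \tau)$. Under this scaling, $\boR$ is multiplied by $\eps^{-5}$. The three identities in \eqref{delta} thus hold with
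\begin{gather*}
S_\eps \prec \frac{\sigma}{\eps} = \eps^{1/2}, \qquad g_1 \prec \frac{\sigma^3}{\eps^4} = \eps^{1/2}, \qquad g_2 \prec \frac{\sigma^4}{\eps^5} = \eps,\\
g_3 \prec \frac{\sigma^{3/2}}{\eps^2} = \eps^{1/4}, \qquad g_4 \prec \frac{\sigma^2}{\eps^2} = \eps, \qquad g_5 \prec \frac{\sigma^{5/2}}{\eps^3} = \eps^{3/4}.
\end{gather*}
Finally, \eqref{tilde} reads
\begin{equation}
\label{close}
Q_\eps - \partial_x w_\eps \prec \eps^{1/4}, \qquad w_\eps(x, \tau) \equiv \frac{\Gamma}{\eps} \int_0^{x/\eps} \chi u_+ \Big( y, \frac{\tau}{\eps^3} \Big) dy.
\end{equation}
By the last assertion of Lemma \ref{sound}, we have $w_\eps - \int_0^x q_\eps^+ \prec \eps^{1/2}$ for bounded $x$. This ends the proof. \qed

\section{Time-independent estimates}
\label{Notime}

\subsection{The Gibbs measure at low temperature}

Let $\phi > 0$ be the normalized ground state of the operator $- \frac{T}{2} \Delta + \frac{1}{2T} F(|\cdot|^2)$ on $L^2(\C)$, and let $\lambda$ be its eigenvalue. The function $\phi$ is radial. The measure $\mu_T$ is the law of the stationary diffusion
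\begin{equation}
\label{sde}
d\Psi = b(\Psi)\, d\x + \sqrt{T}\, d\beta, \qquad b = T \nabla \log \phi,
\end{equation}
whose one-point density is $\phi^2$ (see e.g. \cite[Section 2]{FKV} for this construction in the real-valued case). The real and imaginary parts of $\beta$ are independent standard Brownian motions.

\begin{lemma}
\label{ground}
There exist $c, C, N > 0$ such that, for small $T$, and with $r = |\Psi|$,
$$\int_\C e^{c (r - 1)^2/T} \phi^2 \leq C, \qquad \Big| b(\Psi) + \frac{r^2 - 1}{\sqrt2} \Psi \Big| \leq C \big( T + (r - 1)^2 \big) \langle r \rangle^N.$$
\end{lemma}

\begin{proof}
In this proof, we write $r = 1 + \sqrt{T} y$, and view $\phi$ as a function of $y$. It solves
$$(r \phi')' = r (U - 2 \lambda) \phi, \qquad U = F(r^2)/T = 2 y^2 + O \big( \sqrt{T} |y|^3 \langle r \rangle^N \big), \quad U \geq c y^2.$$
A fixed trial function of $y$ shows that $0 \leq \lambda \leq C$. For any bounded Lipschitz function $\eta$, we have $\int_\C (U - 2\lambda) \eta^2 \phi^2 \leq \int_\C (\eta')^2 \phi^2$. The first estimate follows by taking $\eta = \exp (c' \min(y^2, n))$ with $c'$ small, and letting $n \to \infty$.

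There is $y_0$ such that $U > 2\lambda$ for $|y| \geq y_0$, and $r \phi'$ is increasing in these two regions. Since $r \phi'$ vanishes at $r = 0$, and $\phi \in L^2(\C)$, the function $\phi$ is increasing for $y \leq - y_0$ and decreasing for $y \geq y_0$. Together with Harnack's inequality on $[-y_0, y_0]$, this gives
\begin{equation}
\label{monotone}
\phi(y_1) \leq C \phi(y) \quad \text{whenever $y$ lies between $0$ and $y_1$.}
\end{equation}
Let $\phi_0 = e^{-y^2/\sqrt2}$. The Wronskian $\mathcal{W} = r \phi \phi_0 (\phi'/\phi + \sqrt2 y)$ vanishes at $r = 0$ and at infinity, and
$$\mathcal{W}' = \Big( r \big( U - 2 y^2 + \sqrt2 - 2 \lambda \big) + \sqrt{2T}\, y \Big) \phi \phi_0.$$
We integrate over the whole range of $y$. By \eqref{monotone} and Harnack's inequality, we get $2\lambda = \sqrt2 + O(\sqrt T)$. We next integrate from $y$ to infinity if $y \geq 0$, and from $r = 0$ to $y$ if $y \leq 0$. Using \eqref{monotone} and the Gaussian decay of $\phi_0$, we obtain
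$$|\mathcal{W}| \leq C \sqrt{T} \Big( r \langle y \rangle^2 \langle r \rangle^N + \min \big( 1, r/T \big) \Big) \phi \phi_0.$$
The last term comes from $\sqrt{2T} y$; for $y \leq 0$, we have used that the range of integration has length $r/\sqrt T$. Since $\min(1, r/T) \leq 4 r \langle y \rangle^2$, it follows that
$$|\phi'/\phi + \sqrt2 y| \leq C \sqrt{T} \langle y \rangle^2 \langle r \rangle^N.$$
As $b = \sqrt{T} (\phi'/\phi) \Psi/r$, this implies the second estimate.
\end{proof}

\begin{remark}
\label{existence}
We recall how equilibrium solutions are obtained, for fixed $T$. Replace $\partial_\x^2$ in \eqref{NLS} by the second difference on a periodic lattice. By Liouville's theorem, the resulting system preserves its Gibbs measure. Let the mesh go to zero, and then the period go to infinity. By the Feynman-Kac formula, the interpolated measures converge to $\mu_T$, and they satisfy \eqref{H1} with $\sigma = 1$, uniformly in each of the two limits. The argument giving \eqref{holder} shows that the stationary solutions are tight in $C(\R^2)$. Their limit points are equilibrium solutions.
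\end{remark}

\subsection{Proof of Proposition \ref{apriori}}

If $T = 0$, conservation of the energy gives $\| \partial_\x \Psi \|_{L^2} + \| \rho - 1 \|_{L^2} \leq C \sigma$ at all times. Then \eqref{H1} follows from the Sobolev embedding theorem. We also have $\| \Pi \|_{L^2} \leq C \sigma$, so that \eqref{H2} holds with $\sigma W = \int_0^\x g$.

Let $T > 0$, and set $\mathcal{Z} = d\nu/d\mu_T$. By \eqref{hyp},
$$\int (\log \mathcal{Z})_+ d\nu \leq \frac{\boF(\Psi)}{T} + 1 \leq \frac{2 K_0 \sigma^2}{T}.$$
The event $\{ \log \mathcal{Z}(\Psi(\cdot, 0)) \leq A \sigma^2/T \}$ thus has probability at least $1 - 2K_0/A \geq 1/2$. The conditioned law satisfies $\PP \leq 2 e^{A \sigma^2/T} \PP_{\rm eq}$. Since $T \leq K_0 \sigma^2$, we have, for any random variable $\mathcal{Y}$,
\begin{equation}
\label{transfer}
\PP_{\rm eq}(|\mathcal{Y}| > a) \leq C e^{- c a^2/T} \ \text{ for all } a > 0 \quad \Longrightarrow \quad \| \mathcal{Y} \|_p \leq C' \sigma \sqrt{p}.
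\end{equation}
Indeed, the probability under $\PP$ is at most $2 C \exp(- c a^2/(2 K_0 \sigma^2))$ when $c a^2 \geq 2 A \sigma^2$.

Fix $t$. Under $\PP_{\rm eq}$, the function $\Psi(\cdot, t)$ solves \eqref{sde}. By Lemma \ref{ground}, we may apply \eqref{transfer} to $|\Psi(\x)| - 1$. We also apply it to $\sqrt{T/h}\, (\beta(\x + h) - \beta(\x))$. Then $b = - (\rho - 1) \Psi/\sqrt2 + O(\sigma^2)$ in every $L^p(\PP)$, and \eqref{H1} follows from \eqref{sde}.

Set $e = \Psi/|\Psi|$, with $e = 1$ where $\Psi = 0$, and $\Xi(\x) = \overline{e(\x)} (\beta(\x + 1) - \beta(\x))$. We integrate \eqref{sde} on $[\x, \x + 1]$, and multiply by $\overline{\Psi}(\x)$. In every $L^p(\PP)$, this gives
\begin{equation}
\label{increment}
\frac{1}{\sqrt2} \int_\x^{\x + 1} (\rho - 1) + i \Pi(\x) = \sqrt{T}\, \Xi(\x) - \frac{\rho(\x + 1) - \rho(\x)}{2} + O(\sigma^2).
\end{equation}
After integration in $\x$, we obtain the second line of \eqref{H2}, where $\sigma W$ is a primitive of $\sqrt{2T} \Re \Xi$ or of $\sqrt{T} \Im \Xi$. By the stochastic Fubini theorem,
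\begin{equation}
\label{fubini}
\int_\x^{\x + h} \Xi = \int_\x^{\x + h + 1} \Big( \int_{[\x_1 - 1, \x_1] \cap [\x, \x + h]} \overline{e} \Big) d\beta(\x_1).
\end{equation}
The integrand is adapted, and the integral of its squared modulus is at most $2h$. Hence \eqref{transfer} applies to $\sqrt{T/h} \int_\x^{\x + h} \Xi$, and gives the first line of \eqref{H2}. \qed

\section{Compactness methods}
\label{Compactness}

\subsection{Proof of Theorem \ref{main}}

We first assume \eqref{H1} and \eqref{H2}. These conditions are invariant under the reflection $\x \mapsto - \x$, which exchanges $q_\eps^+$ and $q_\eps^-$. It is therefore enough to consider $q_\eps^+$. That $\Psi$ does not vanish for $|x|, |\tau| \leq 1/\eps$, with probability tending to one, follows from Lemma \ref{sound}.

Fix $I$, and $J$ containing $0$, and let $w_\eps$ be as in \eqref{close}. We have seen that \eqref{H2} holds for $\chi u_+$. After rescaling, we obtain for each $\tau$ a decomposition $w_\eps(\cdot, \tau) = W_\tau + \tilde W_\tau$ such that, on $J$,
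\begin{equation}
\label{decomposition}
\begin{gathered}
\| W_\tau(x + h) - W_\tau(x) \|_p \leq C \sqrt{p h},\\
\| \tilde W_\tau(x + h) - \tilde W_\tau(x) \|_p \leq C_p \min(\eps, h)^{1/2} \leq C_p \eps^{1/10} h^{2/5}.
\end{gathered}
\end{equation}
For $h \leq \eps$, we have used here that $\chi u_+ = \boO(\sigma)$. By Kolmogorov's criterion, $\| [W_\tau]_J \|_p \leq C \sqrt{p}$ and $\| [\tilde W_\tau]_J \|_p \leq C_p \eps^{1/10}$.

Consider a grid of step $\eps^5$ in $I$. With probability tending to one, $[\tilde W_\tau]_J \leq 1$ at all its points. Moreover, $\partial_\tau \partial_x w_\eps \prec \eps^{-5} \sigma$ by \eqref{system}. Hence, by \eqref{close}, there is an event of probability tending to one on which
$$\Big[ \int_0^x Q_\eps(\cdot, \tau) \Big]_J \leq 2 + [W_{\tau^*}]_J \quad \text{for all } \tau \in I,$$
where $\tau^*$ is the nearest point of the grid. On this event, the integral \eqref{expo} for $Q_\eps$ has bounded expectation. By Proposition \ref{normal}, Lemma \ref{ascoli} and Markov's inequality, the primitives of $Q_\eps$ are tight in $C(J' \times I)$. So are those of $q_\eps^+$, which have the same limit points. Since $I$ and $J$ are arbitrary, $q_\eps^+$ is tight in $C(\R, \boX)$.

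Let $q = w'$ be a limit point. For each $z$ and each test function, the difference of the two sides of \eqref{lax} defines a continuous functional. By Lemma \ref{consistency}, its value at $Q_\eps$ tends to zero in probability. It thus vanishes almost surely at $q$. Using a countable dense family, we conclude that $q$ is almost surely a Lax solution. By \eqref{decomposition} and Fatou's lemma, it satisfies the assumption of Lemma \ref{random}. It is therefore admissible.

We now assume only \eqref{hyp}. By Proposition \ref{apriori}, the law of $\Psi_\eps$ dominates $1 - 2K_0/A$ times a law to which the above applies. As $A$ is arbitrary, the non-vanishing property and tightness persist, and the limit points are still carried by pairs of admissible solutions.

Admissible solutions form a Borel subset of the Polish space $C(\R, \boX)$. By Theorem \ref{unique}, the continuous map $q \mapsto q(\cdot, 0)$ is injective on this set. By the Lusin-Souslin theorem, its image and its inverse $\boK$ are Borel. Every limit point satisfies $q^\pm = \boK(q^\pm(\cdot, 0))$ almost surely, so that its law is determined by that of its initial data. This proves the last assertion. \qed

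\subsection{Proof of Corollary \ref{energy}}

Since $\rho = 1 + O(\sigma)$ uniformly, we have at all times
\begin{equation}
\label{expansion}
E(\Psi_\eps) = \frac12 \big\| \partial_\x |\Psi_\eps| \big\|_{L^2}^2 + \big( 1 + O(\sigma) \big) \frac{\eps^3}{2 \Gamma^2} \Big( \| q_\eps^+ \|_{L^2}^2 + \| q_\eps^- \|_{L^2}^2 \Big).
\end{equation}
On bounded subsets of $L^2(\R)$, weak convergence coincides with convergence in $\boX$. The first assertion thus follows from Theorem \ref{main} and Proposition \ref{known}. For the second one, let $\tau_\eps \to \tau$. By \eqref{expansion}, and since $E$ and the $L^2$-norm of $q^\pm$ are conserved,
$$\limsup_{\eps \to 0} \sum_\pm \| q_\eps^\pm(\cdot, \tau_\eps) \|_{L^2}^2 \leq \sum_\pm \| q_0^\pm \|_{L^2}^2 = \sum_\pm \| q^\pm(\cdot, \tau) \|_{L^2}^2.$$
The weak convergence of $q_\eps^\pm(\cdot, \tau_\eps)$ to $q^\pm(\cdot, \tau)$ is therefore strong. \qed

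\subsection{Proof of Corollary \ref{thermal}}

We use the notation of Section \ref{Notime}, with $T = T_\eps$. Under $\mu_T$, the formula
$$d\beta^\pm = \frac{\Re (\overline{e}\, d\beta) \mp \Im (\overline{e}\, d\beta)}{\sqrt2}, \qquad \beta^\pm(0) = 0,$$
defines two independent standard Brownian motions. The initial law of the statement is given by
\begin{equation}
\label{shift}
\frac{d\nu}{d\mu_T} = \exp \sum_\pm \Big( \int_\R h^\pm d\beta^\pm - \frac12 \int_\R (h^\pm)^2 \Big), \qquad h^\pm(\x) = \frac{\eps^2}{\Gamma \sqrt{T}}\, a^\pm(\pm \eps \x).
\end{equation}
By Girsanov's theorem, $\beta^\pm - \int_0^\x h^\pm$ are independent Brownian motions under $\nu$. The free energy is $\frac{T}{2} \sum_\pm \| h^\pm \|_{L^2}^2$, which is the announced value. In particular, \eqref{hyp} holds.

We claim that, for fixed $x$ and in $\nu$-probability,
\begin{equation}
\label{data}
\int_0^x q_\eps^\pm(\cdot, 0) = \pm \frac{\Gamma \sqrt{T}}{\eps} \beta^\pm \Big( \pm \frac{x}{\eps} \Big) + o(1).
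\end{equation}
By Proposition \ref{apriori}, Lemma \ref{sound} and \eqref{increment}, this is true if $\beta^\pm$ is replaced by $\int_0^\x (\Re \Xi \mp \Im \Xi)/\sqrt2$. Outside two unit intervals, the integrand in \eqref{fubini} differs from $\overline{e}(\x_1)$ by a bounded adapted process. This process tends to zero in probability, uniformly for $|\x_1| \leq |x|/\eps$. Under $\nu$, the process $\beta$ is a Brownian motion with a drift bounded by $|h^+| + |h^-|$. Since $T \leq C \eps^3$, the It\^o isometry gives \eqref{data}.

The right-hand side of \eqref{data} is the sum of $\int_0^x a^\pm$, of a Brownian motion of variance $\Gamma^2 T |x|/\eps^3$, and of a negligible term. As the initial data are tight by Theorem \ref{main}, they converge in law in $\boX^2$ to $a^\pm + \Gamma \sqrt{T_0}\, \xi^\pm$. The conclusion follows from Theorem \ref{main} and Proposition \ref{known}. \qed

\end{document}
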